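\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def \B{\mathcal{B}}
\def \C{\mathcal{C}}
\def \D{\mathcal{D}}
\def \E{\mathcal{E}}
\def \O{\mathcal{O}}
\def \P{\mathcal{P}}
\def \R{\mathcal{R}}
\def \g{\mathfrak{g}}
\def \h{\mathfrak{h}}
\def \u{\mathfrak{u}}
\def \t{\mathfrak{t}}
\def \one{\mathbf{1}}
\def \cl{\mathrm{cl}}
\def \PaB{\mathrm{PaB}}
\def \PaCD{\mathrm{PaCD}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[COQUASITRIANGULAR HOPF ALGEBRAS AND THE CHEVALLEY PROPERTY]
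{ON THE CLASSIFICATION OF COQUASITRIANGULAR HOPF ALGEBRAS AND BRAIDED CATEGORIES WITH THE CHEVALLEY PROPERTY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We work over an algebraically closed field of characteristic 0. We show that a braided tensor category with the Chevalley property is classified by its semisimple part, a pronilpotent Lie algebra in the M\"uger center of that part, and an infinitesimal braiding. No finiteness, growth condition or fiber functor is assumed. From this we classify up to isomorphism, in terms of classical $r$-matrices, the coquasitriangular pointed Hopf algebras of arbitrary dimension and the finite-dimensional coquasitriangular Hopf algebras with the dual Chevalley property.

\vskip 10pt

\noindent{\bf 2020 MR Subject Classification} \ \ 16T05, 16T25, 18M15, 17B62
\end{abstract}

\section{introduction}

Drinfeld's quasitriangular Hopf algebras \cite{d1} are those whose modules form braided tensor categories, and the coquasitriangular ones play the same role for comodules. They include all Drinfeld doubles, so a classification has to impose some condition. A natural one is the Chevalley property, which asks that tensor products of simple objects be semisimple. For the comodules over a Hopf algebra it means that the coradical is a Hopf subalgebra, and it is then called the dual Chevalley property. Pointed Hopf algebras are the basic examples.

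Several parts of this class are understood in characteristic 0. Andruskiewitsch, Etingof and Gelaki \cite{aeg} settled the finite-dimensional triangular case. Huang and Liu \cite{hl} used Hopf quivers to present the finite-dimensional coquasitriangular pointed Hopf algebras by generators and relations. Bontea and Nikshych \cite{bn} classified the finite pointed braided tensor categories which have a fiber functor; see also \cite{ag} for coradically graded ones without a fiber functor. Beyond the finite case, Etingof and Gelaki \cite{eg} classified the braided categories of exponential growth whose squared braiding is trivial on simple objects, together with the fiber functors that are standard on the semisimple part. In each of these works the semisimple part is pointed or symmetric, and the size of the category is restricted. One may ask whether the Chevalley property alone suffices.

Our first aim is to show that it does. Let $\B$ be any semisimple braided tensor category, $\u$ a pronilpotent Lie algebra in its M\"uger center, and $t$ an infinitesimal braiding on the $\u$-modules in $\B$ which vanishes on $\B.$ A Drinfeld associator turns these data into a braided tensor category $\C(\B,\u,t).$ Theorem 4.3 says that every braided tensor category with the Chevalley property arises in this way from an essentially unique triple. For finite categories the data reduce to a braided fusion category, an odd object of its M\"uger center and a symmetric form on that object (Corollary 5.2).

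As in \cite{ek2,eg}, we use Drinfeld's method \cite{d3} of removing the unipotent monodromy from a braiding. That method requires the pure braid groups to act unipotently, which fails unless $\B$ is symmetric. The new step is Proposition 3.2: under the Chevalley property, the unipotent Jordan parts of the standard generators of a pure braid group again satisfy the pure braid relations.

We then apply the theorem to Hopf algebras. Theorem 6.4 classifies up to isomorphism all coquasitriangular Hopf algebras $(H,\R)$ which are pointed, or whose coradical is a finite-dimensional Hopf subalgebra. The dimension of $H$ is arbitrary, and the form $\R$ is classified along with $H.$ The answer is given by solutions of the classical Yang--Baxter equation. The case of a finite group algebra as coradical and finite-dimensional $H$ contains the main theorem of \cite{hl}. We also obtain the Hopf 2-cocycles of all connected solvable algebraic groups (Corollary 6.6), where Gelaki \cite{g} recently treated the cocycles with trivial or central toral part and left the general case open. When the coradical is an infinite-dimensional Hopf subalgebra other than a group algebra, our classification is only up to braided equivalence of comodule categories.

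The ground field $k$ is always algebraically closed of characteristic 0. Tensor categories are understood as in \cite{egno}, so they are locally finite, abelian and rigid, but need not be finite. Associativity constraints are suppressed unless they are being changed. We write $c^2_{X,Y}=c_{Y,X}c_{X,Y},$ and $\sigma_i$ for the standard generators of the braid group $B_n.$ The pure braid group is $P_n.$

\section{the chevalley property and infinitesimal braidings}

Here we fix notation and collect the tools.

\subsection{}
Let $\C$ be a braided tensor category with the Chevalley property. We use three tensor subcategories:
\begin{itemize}
\item $\B$ consists of the semisimple objects;
\item $\E$ is the M\"uger center of $\B,$ consisting of the $W\in\B$ with $c^2_{W,Y}=1$ for all $Y\in\B$;
\item $\D$ consists of the objects all of whose composition factors lie in $\E.$
\end{itemize}
We call $\C$ \emph{classical} if $c^2_{X,Z}=1$ for all $X\in\D$ and $Z\in\C.$

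The category $\Ind\C$ is the category of comodules over a coalgebra, so it has socle filtrations and injective hulls. A tensor product with an injective object is injective. By duality and the Chevalley property,
\begin{equation}\label{soc}
\soc(X\otimes Y)=\soc(X)\otimes Y \qquad (X\in\Ind\C,\ Y\in\Ind\B).
\end{equation}
Let $I$ be the injective hull of the unit object $\one.$

\begin{lemma}\label{basic}
\begin{enumerate}
\item We have $I\in\Ind\D.$ Every object of $\C$ embeds in some $Y\otimes X$ with $Y\in\B$ and $X\in\D.$
\item For $Y,Y'\in\B$ the automorphism $c^2_{Y,Y'}$ is semisimple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y\in\B.$ The endomorphism $c^2_{I,Y}-1$ kills $\soc(I\otimes Y)=\one\otimes Y,$ so it lowers the socle filtration of $I\otimes Y.$ By \eqref{soc} this filtration is that of $I$ tensored with $Y.$ Hence $c^2_{W,Y}=1$ for each socle layer $W$ of $I,$ and $I\in\Ind\D.$ An object $Z$ embeds in its injective hull $\soc(Z)\otimes I,$ hence in $\soc(Z)\otimes X$ for some $X\subset I$ of finite length.

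(2) This is well known, see \cite{e}. The Drinfeld morphism $\psi_Y:Y\to Y^{**}$ satisfies $\psi_Y\otimes\psi_{Y'}=\psi_{Y\otimes Y'}c^2$ \cite[Section 8.9]{egno}. The Drinfeld morphism $\psi'$ of the reverse braiding satisfies the same with $c^{-2}.$ So $\theta=\psi'^{-1}\psi$ is an automorphism of the identity functor of $\B$ with $\theta_{Y\otimes Y'}=(\theta_Y\otimes\theta_{Y'})c^{-4}.$ As $\theta$ is a scalar on each simple object, $c^4$ is semisimple, and so is $c^2.$
\end{proof}

\subsection{}
Now let $\B$ be any semisimple braided tensor category, with M\"uger center $\E.$ A pronilpotent Lie algebra $\u$ in $\E$ is an inverse limit of nilpotent Lie algebras in $\E.$ Let $V\in\Ind\E$ be its continuous dual, and $\O\in\Ind\E$ the continuous dual of its completed enveloping algebra.

We use the theorems of Cartier--Milnor--Moore and Poincar\'e--Birkhoff--Witt. Their proofs by Eulerian idempotents consist of universal formulas over $\mathbb{Q},$ so they apply in $\Ind\E$; see \cite[Section 7.2]{f} for the dual form. They say that $\u\mapsto\O$ is an anti-equivalence onto the connected commutative Hopf algebras in $\Ind\E,$ and that $\O\cong\Sym V$ as an algebra. Here $V=\O^+/(\O^+)^2$ is embedded in $\O$ by the first Eulerian idempotent. The same statement for $\gr\O$ shows that the coradical filtration of $\O$ is generated by its restriction to $V.$

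Let $\Rep_\B(\u)$ be the category of nilpotent $\u$-modules in $\B,$ that is, of $\O$-comodules in $\B.$ With the braiding of $\B$ it is a classical braided tensor category with semisimple part $\B.$

\subsection{}
An \emph{infinitesimal braiding} on $\C$ is a natural endomorphism $t_{X,Y}$ of $X\otimes Y$ such that
\begin{gather}
c_{X,Y}\,t_{X,Y}=t_{Y,X}\,c_{X,Y}, \label{t1}\\
t_{X,Y\otimes Z}=t_{X,Y}\otimes1+(c_{X,Y}^{-1}\otimes1)(1\otimes t_{X,Z})(c_{X,Y}\otimes1).\label{t2}
\end{gather}
The notion is due to Cartier \cite{c} for symmetric categories, and is studied for braided ones in \cite{absw}. In this paper we always require in addition that $t_{Y,Y'}=0$ for $Y,Y'\in\B.$

Let $\t_n$ be the completed Drinfeld--Kohno Lie algebra. It has generators $t_{ij}=t_{ji}$ and relations $[t_{ij},t_{kl}]=0=[t_{ij},t_{ik}+t_{jk}]$ for distinct indices.

\begin{lemma}\label{tn}
An infinitesimal braiding defines a natural nilpotent action of $\t_n$ on $Z_1\otimes\cdots\otimes Z_n.$ Braids conjugate the $t_{ij}$ according to their underlying permutations, and doubling a strand replaces $t_{ij}$ by the sum of its two copies.
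\end{lemma}

\begin{proof}
Let $t_{12}=t\otimes1.$ By naturality of $c,$ the right side of \eqref{t2} is $t_{12}+\sigma_2t_{12}\sigma_2^{-1}.$ Naturality of $t_{X,-}$ with respect to $c_{Y,Z}$ now gives $\sigma_2^2t_{12}\sigma_2^{-2}=t_{12}.$ Thus $t_{12}$ commutes with $\sigma_1,\sigma_2^2,\sigma_3,\dots,\sigma_{n-1},$ which generate the preimage of $S_2\times S_{n-2}$ in $B_n.$ So $t_{ij}=b^{-1}t_{12}b$ does not depend on the braid $b$ moving the strands $i,j$ to the first two places.

The doubling rule follows from \eqref{t2}, and the relations of $\t_n$ follow from it by naturality. Each $t_{ij}$ vanishes when all $Z_l$ lie in $\B,$ so it lowers the tensor product of the socle filtrations.
\end{proof}

\subsection{}
Let $\PaB$ be the operad in groupoids whose objects are parenthesized orderings of $\{1,\dots,n\}$ and whose morphisms are braids. Its operations double, insert and delete strands. A braided monoidal structure is the same as an action of $\PaB.$ Let $\PaB_k$ be the Malcev completion; its automorphism groups are the prounipotent completions $P_n(k).$ Let $\PaCD$ be the operad with the same objects in which every set of morphisms is $\exp\t_n.$

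We fix a Drinfeld associator $\Phi(a,b)=1+\frac1{24}[a,b]+\cdots.$ By \cite{d3}, in the form given in \cite{b} and \cite[Chapter 10]{f}, it defines an isomorphism of operads
\[ \varphi:\PaB_k\longrightarrow\PaCD. \]
This isomorphism is the identity on objects. It sends the braiding to $e^{t_{12}/2}$ and the associativity constraint to $\Phi(t_{12},t_{23}).$

\section{unipotent parts of pure braids}

In this section $\C$ is a braided tensor category with the Chevalley property. We split off the unipotent part of its monodromy, and so reduce its study to the classical case.

\subsection{}
Everything rests on the following commutation property.

\begin{lemma}\label{commute}
Let $Y_1,\dots,Y_n\in\B$ and $X\in\D.$ On $Y_1\otimes\cdots\otimes Y_n\otimes X,$ every pure braid on the first $n$ factors commutes with every endomorphism $f$ of $Y_n\otimes X.$
\end{lemma}

\begin{proof}
By duality, $f$ corresponds to a morphism ${}^*Y_n\otimes Y_n\to X\otimes X^*.$ Its image $W$ is a quotient of an object of $\B$ and a subobject of an object of $\D.$ Hence $W\in\E.$ Therefore $f=(1\otimes\mu)(\delta\otimes1)$ for some $\delta:Y_n\to Y_n\otimes W$ and $\mu:W\otimes X\to X.$

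Let $p\in P_n.$ By naturality, $\delta$ intertwines the actions of $p$ on $(Y_1,\dots,Y_n)$ and on $(Y_1,\dots,Y_n\otimes W).$ The latter action is $p\otimes1_W,$ since $W$ has trivial monodromy with every $Y_i.$ As $p$ obviously commutes with $\mu,$ it commutes with $f.$
\end{proof}

\begin{proposition}\label{unip}
For $Z_1,\dots,Z_n\in\C$ there is a unique action $p\mapsto p_u$ of $P_n$ on $Z_1\otimes\cdots\otimes Z_n$ such that $p_u$ is the unipotent Jordan part of $p$ whenever $p$ is conjugate to $\sigma_1^2$ in $B_n.$ It has the following properties.
\begin{enumerate}
\item It is natural in the $Z_i,$ unipotent, and trivial if all $Z_i$ lie in $\B.$
\item We have $bp_ub^{-1}=(bpb^{-1})_u$ for $b\in B_n.$
\item It is compatible with doubling, inserting and deleting strands.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness holds because the conjugates of $\sigma_1^2$ generate $P_n.$ For existence, suppose first that $Z_i=Y_i\otimes X_i$ with $Y_i\in\B$ and $X_i\in\D.$ Consider the action of $P_{2n}$ on
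\[ M=Y_1\otimes\cdots\otimes Y_n\otimes X_1\otimes\cdots\otimes X_n. \]
We have $P_{2n}=(P_n\otimes1)\ltimes N,$ where $N$ is the kernel of deleting the last $n$ strands. The group $N$ is generated by the standard generators $x_{ij}$ with $j>n.$ It acts trivially when all $X_j$ are simple. By naturality it therefore acts unipotently in general.

The actions of $P_n\otimes1$ and $N$ on $M$ commute. Indeed, this is clear for the $x_{ij}$ with $n<i<j.$ For $i\le n<j$ we have $x_{ij}=w^{-1}\sigma_n^2w$ with $w\in B_n\times B_n.$ The braid $w$ normalizes $P_n\otimes1,$ and $\sigma_n^2$ commutes with $P_n\otimes1$ by Lemma \ref{commute}.

Identify $Z_1\otimes\cdots\otimes Z_n$ with $M$ by a shuffle braid in which the $Y$-strands do not cross each other. Then $p\in P_n$ acts as $(p\otimes1)\nu(p)$ with $\nu(p)\in N.$ The commutation just proved shows that $p\mapsto\nu(p)$ is a unipotent action of $P_n$ on $M.$ We put $p_u=\nu(p).$ If $p$ is conjugate to $\sigma_1^2,$ then $p\otimes1$ is semisimple by Lemma \ref{basic}(2). So $(p\otimes1)\nu(p)$ is the Jordan decomposition of $p,$ as required.

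For general $Z_i,$ choose embeddings $Z_i\subset Y_i\otimes X_i$ by Lemma \ref{basic}(1). The Jordan parts of an operator are polynomials in it. Hence the $p_u$ for generators $p$ preserve $Z_1\otimes\cdots\otimes Z_n$ and restrict to Jordan parts there. This gives the action. Properties (1) and (2) follow, because morphisms which intertwine two operators intertwine their Jordan parts.

For (3) it suffices to treat a generator $p,$ and then insertion and deletion are clear. Let $p'\in P_{n+1}$ be obtained by doubling the $i$th strand. By naturality we may assume that all $n+1$ objects have the form $Y\otimes X.$ The operator $p'\otimes1$ comes from the action of $p$ on objects of $\B,$ one of which is a tensor product, so it is semisimple. Hence $p'_u=\nu(p')$ is the unipotent Jordan part of $p'.$ But $p'$ acts as $p$ does on $(Z_1,\dots,Z_i\otimes Z_i',\dots,Z_n).$ Thus $p'_u=p_u.$
\end{proof}

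Being unipotent, the action extends uniquely to $P_n(k),$ with the same properties.

\subsection{}
Let $\P$ be the operad with the same objects as $\PaB$ whose morphisms are the pairs $(b,h)$ of parallel morphisms in $\PaB$ and $\PaCD.$ It contains two copies of $\PaB,$ namely
\[ q(b)=(b,\varphi(b)),\qquad \cl(b)=(b,1). \]
Every morphism of $\P$ is uniquely of the form $q(b)(1,\varphi(p))$ with $p\in P_n(k).$ It is also uniquely of the form $\cl(b)(1,h)$ with $h\in\exp\t_n.$

Suppose that $\C_0$ is classical and has an infinitesimal braiding $t.$ By Lemma \ref{tn}, the rule $(b,h)\mapsto bh$ is an action of $\P$ on $\C_0.$ Restricting it along $q$ gives a new braided structure $\C_0^t$ on the same category and the same tensor product functor. Its braiding is $ce^{t/2},$ and its associativity constraint is the old one composed with $\Phi(t_{12},t_{23}).$ For symmetric $\C_0$ this is the construction of Drinfeld and Cartier \cite{d2,c}; see \cite{ersw} for related constructions in the braided case.

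\begin{proposition}\label{deq}
The assignment $(\C_0,t)\mapsto\C_0^t$ is a bijection from classical categories with an infinitesimal braiding to braided tensor categories with the Chevalley property. It does not change $\B.$ Braided tensor equivalences $\C_0^t\to(\C_0')^{t'}$ are the same as braided tensor equivalences $\C_0\to\C_0'$ which preserve the infinitesimal braidings.
\end{proposition}

\begin{proof}
We first note that a change of associativity constraint which is trivial on $\B$ preserves rigidity. Keep the old evaluation and coevaluation of $X.$ The two new zigzag composites are natural in $X$ and are identities for $X\in\B,$ so they are invertible. After correcting the evaluation by one of them we obtain a duality. In particular $\C_0^t$ is a tensor category, and it has the Chevalley property.

Conversely, let $\C$ be given. By Proposition \ref{unip}, the rule
\[ q(b)(1,\varphi(p))\longmapsto b\,p_u \]
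is an action of $\P$ on $\C.$ Restrict it along $\cl$ to obtain a braided structure $\C_0,$ and let $e^t=(c^2)_u$ be the action of $(1,e^{t_{12}}).$ Relations \eqref{t1} and \eqref{t2} hold in $\C_0$ because they hold in $\P.$ On $\B$ nothing is changed and $t=0.$

The braiding of $\C_0$ is $ce^{-t/2},$ and its square is the semisimple Jordan part of $c^2.$ If $X\in\D,$ then $c^2_{X,Z}$ is unipotent for every $Z,$ since it is trivial on composition factors. So $\C_0$ is classical. The action of $\P$ is the one attached to $(\C_0,t),$ whence $\C=\C_0^t.$

Now start from a pair $(\C_0,t).$ The squared braiding $c^2$ of $\C_0$ is semisimple. Indeed, on $(Y\otimes X)\otimes(Y'\otimes X')$ it is conjugate to $c^2_{Y,Y'}\otimes1,$ and Lemma \ref{basic} applies. So $c^2e^t$ is the Jordan decomposition of the squared braiding of $\C_0^t.$ The given action of $\P$ and the action constructed from $\C_0^t$ thus agree on $q(\PaB)$ and on $(1,e^{t_{12}}).$ The conjugates of the latter generate a Zariski dense subgroup of $\exp\t_n,$ so the two actions coincide. This proves bijectivity.

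Finally, a braided tensor equivalence intertwines Jordan parts. Hence both kinds of equivalences in the statement are exactly those which intertwine the actions of $\P.$
\end{proof}

\section{lie-theoretic setting for braided categories with the chevalley property}

The purpose of this section is to identify the classical categories and to complete the classification.

\subsection{}
Let $\C$ be classical, so that $\Ind\D$ is symmetric. The next lemma provides a Levi decomposition. It is close in spirit to the monoidal splitting theorem of Andr\'e and Kahn \cite{ak}, and the device of adjoining splittings to an algebra is taken from Deligne \cite[Section 7]{de1}.

\begin{lemma}\label{levi}
The object $I$ carries a commutative algebra structure, unique up to isomorphism.
\end{lemma}

\begin{proof}
Let $A$ be a commutative algebra in $\Ind\D$ with $\soc A=\one,$ embedded in $I$ as an object. Let $W=\soc(I/A),$ and let $M\subset I$ be the preimage of $W.$ Put
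\[ A'=A\otimes_{\Sym A}\Sym M. \]
The $\Sym A$-module $\Sym M$ is filtered with free layers $\Sym A\otimes\Sym^nW.$ Hence the filtration of $A'$ by degree in $M$ has layers $A'_n/A'_{n-1}=A\otimes\Sym^nW.$ In particular $M\subset A'.$

We claim that $\soc A'=\one.$ For $n\ge1$ let $Q$ be the quotient of $\Sym^nM$ by the image of $A\otimes A\otimes\Sym^{n-2}M.$ It is an extension
\[ 0\to A\otimes\Sym^{n-1}W\to Q\to\Sym^nW\to0. \]
The natural map $Q\to A'_n/A'_{n-2}$ identifies $Q$ with the preimage of $\Sym^nW=\soc(A'_n/A'_{n-1}).$ So $Q$ contains $\soc(A'_n/A'_{n-2}).$

Polarization, given in symbols by $m_1\cdots m_n\mapsto\sum_i m_i\otimes\prod_{j\ne i}\bar m_j,$ defines a morphism $Q\to M\otimes\Sym^{n-1}W.$ It is the identity on $A\otimes\Sym^{n-1}W.$ On the quotients it induces the polarization $\Sym^nW\to W\otimes\Sym^{n-1}W,$ which is injective in characteristic 0. So it is injective. By \eqref{soc} the socle of $M\otimes\Sym^{n-1}W$ is $\one\otimes\Sym^{n-1}W.$ Hence $\soc Q\subset A\otimes\Sym^{n-1}W,$ and therefore $\soc A'_n\subset A'_{n-1}.$ The claim follows.

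The inclusion $M\subset I$ now extends to a morphism $A'\to I,$ which is injective because it is so on the socle. Start with $\one$ and iterate the step $A\mapsto A'.$ This gives a chain of commutative algebras inside $I.$ It exhausts the socle filtration, so its union is $I.$

Let $I'$ be the same object with another commutative algebra structure. An algebra map $A\to I'$ extends to a morphism $M\to I'$ by injectivity, hence to an algebra map $A'\to I'.$ In the limit we get an algebra map $I\to I'.$ It is bijective on socles, so it is an isomorphism.
\end{proof}

\begin{proposition}\label{classical}
A classical category $\C$ is equivalent to $\Rep_\B(\u)$ for some $\u,$ by a braided tensor equivalence which is the identity on $\B.$ Every braided tensor equivalence $\Rep_\B(\u)\to\Rep_\B(\u')$ which is the identity on $\B$ is isomorphic to one induced by an isomorphism $\u\cong\u'.$ The isomorphism of functors may be taken to be the identity on $\B.$
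\end{proposition}

\begin{proof}
Put $\Pi(X)=\soc(I\otimes X).$ Tensoring with $I$ splits short exact sequences, so $\Pi:\C\to\B$ is exact. It is the identity on $\B,$ hence faithful. The multiplication map $I\otimes\Pi(X)\to I\otimes X$ is a morphism of injective objects which is bijective on socles. So it is an isomorphism of $I$-modules.

The algebra $I$ is commutative and has trivial monodromy with all objects. Hence $X\mapsto I\otimes X$ is a braided monoidal functor to $I$-modules. It is fully faithful on $\Ind\B,$ because $\soc I=\one.$ Thus $\Pi$ is a braided tensor functor, and its right adjoint is $Y\mapsto Y\otimes I.$

Tannakian reconstruction over $\B$ \cite[Chapter 9]{m}, or Beck's theorem, now identifies $\C$ with the category of comodules in $\B$ over the commutative Hopf algebra $\O=\Pi(I)\in\Ind\E.$ The socle filtration of $I$ shows that $\O$ is connected. Subsection 2.2 gives $\u.$

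For $\Rep_\B(\u)$ we may take $I=\O,$ and then $\Pi$ is the forgetful functor. An equivalence as in the statement carries $\O$ to an algebra isomorphic to $\O',$ by the uniqueness in Lemma \ref{levi}. So it commutes with the forgetful tensor functors, up to an isomorphism which is the identity on $\B.$ By reconstruction it is induced by an isomorphism of Hopf algebras $\O\cong\O'.$
\end{proof}

\subsection{}
Write $\C(\B,\u,t)=\Rep_\B(\u)^t.$ Combining Propositions \ref{deq} and \ref{classical}, we obtain the first main result.

\begin{theorem}\label{main}
The braided tensor categories with the Chevalley property are, up to equivalence, exactly the categories $\C(\B,\u,t).$ Here $\B$ is a semisimple braided tensor category, $\u$ is a pronilpotent Lie algebra in its M\"uger center, and $t$ is an infinitesimal braiding on $\Rep_\B(\u)$ vanishing on $\B.$

Two such categories are equivalent if and only if there are a braided tensor equivalence $\B\to\B'$ and a compatible isomorphism $\u\to\u'$ carrying $t$ to $t'.$
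\end{theorem}

In particular, the theorem describes the comodule category of every coquasitriangular Hopf algebra or Majid algebra with the dual Chevalley property.

\section{examples}

We now make the datum $t$ explicit when $\B$ is pointed or is a fusion category.

\subsection{}
If $\B$ is a fusion category, put $\h=0.$ If $\B$ is pointed with group of simple objects $\Gamma,$ put $\h=\Hom(\Gamma,k),$ and let $x\in\h$ act on the component of degree $\gamma$ of any object by the scalar $x(\gamma).$ In both cases
\[ \g=\h\ltimes\u \]
is a Lie algebra acting on every object of $\Rep_\B(\u).$ Its continuous dual $\g^\vee\in\Ind\E$ is $V$ in the first case and $(\Gamma\otimes_{\mathbb Z}k)\oplus V$ in the second.

By a tensor in $\g^{\otimes n}$ we mean a form on $(\g^\vee)^{\otimes n},$ which in this section is a morphism to $\one.$ It acts on $X_1\otimes\cdots\otimes X_n$ as follows: apply the coactions $X_i\to X_i\otimes\g^\vee,$ collect the copies of $\g^\vee$ using the braiding, and evaluate the form. The braiding also defines $t^{21}$ and the other permutations of tensors.

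\begin{lemma}\label{tensor}
In these two cases, the infinitesimal braidings on $\Rep_\B(\u)$ are exactly the symmetric $\u$-invariant tensors $t\in\g\otimes\g$ whose component in $\h\otimes\h$ is zero.
\end{lemma}

\begin{proof}
Such a tensor clearly defines an infinitesimal braiding. Conversely, let $t$ be one. Composing $t_{\O,\O}$ and $t_{\O,Y}$ with counits gives morphisms $\O\otimes\O\to\one$ and $\O\otimes Y\to Y$ for $Y\in\B.$ Naturality with respect to the multiplication of $\O,$ together with \eqref{t1} and \eqref{t2}, shows that they are derivations in each argument $\O.$ So they factor through
\[ \tau:V\otimes V\to\one,\qquad \delta_Y:V\otimes Y\to Y. \]
Moreover $\delta$ is natural in $Y$ and satisfies the Leibniz rule
\[ \delta_{Y\otimes Y'}=\delta_Y\otimes1+(1\otimes\delta_{Y'})(c_{V,Y}\otimes1). \]

By adjunction, a natural endomorphism of the underlying object of $X\otimes X'$ is determined by its values on cofree comodules $Y\otimes\O$ and $Y'\otimes\O,$ followed by counits. Expand $t$ on these by \eqref{t2} and use $t_{Y,Y'}=0.$ We find that $t$ is the sum of the operators defined by $\tau,$ by $\delta,$ and by the transpose of $\delta.$

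If $\B$ is pointed, the Leibniz rule says that $\delta$ is a homomorphism $\Gamma\to\Hom(V,\one).$ This is a tensor in $\u\otimes\h.$

If $\B$ is fusion, let $V'\subset V$ have finite length. By the Leibniz rule, $c(1+\delta)$ is a half-braiding on $\one\oplus V',$ making it an extension of $V'$ by $\one$ in the Drinfeld center of $\B.$ That center is semisimple \cite[Theorem 9.3.2]{egno}, so the extension splits. Since $c$ is natural with respect to the splitting, this forces $\delta=0$ on $V'.$ Hence $\delta=0.$

So $t$ is a tensor in both cases. Tensors act faithfully. Therefore \eqref{t1} gives symmetry, and the $\u$-linearity of $t_{X,X'}$ gives invariance.
\end{proof}

Thus a pointed braided tensor category of any size is given by an abelian group $\Gamma$ with a quadratic form, a pronilpotent color Lie algebra graded by the radical of the associated bilinear form, and a tensor $t$ as in the lemma.

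For instance, take $\Gamma=\mathbb Z$ and $\u=kx$ in degree 0. The objects are graded spaces with a nilpotent operator $x$ of degree 0. On components of degrees $m$ and $n$ the braiding is the flip composed with
\[ q^{mn}\exp\bigl(a(n\,x\otimes1+m\,1\otimes x)+b\,x\otimes x\bigr), \qquad q\in k^\times,\ a,b\in k. \]
For $a\ne0$ the subcategories $\B$ and $\D$ do not centralize each other.

\subsection{}
Let $\B$ be a fusion category. By Deligne's theorem \cite{de2}, $\E$ is the category of representations of a finite group, with the symmetry modified by a central element $z$ with $z^2=1.$ An object $V\in\E$ is \emph{odd} if $z$ acts on it by $-1.$ Equivalently, $\Sym^nV=0$ for large $n.$

\begin{corollary}\label{finite}
Finite braided tensor categories with the Chevalley property are classified by triples $(\B,V,t),$ where $\B$ is a braided fusion category, $V$ is an odd object of its M\"uger center, and $t:\Sym^2V\to\one$ is a morphism. The category attached to a triple is the tensor category of $\Sym V$-comodules in $\B,$ with braiding $ce^{t/2}.$ If it is nondegenerate, then it is semisimple.
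\end{corollary}

\begin{proof}
The category $\C(\B,\u,t)$ is finite if and only if $\B$ is fusion and $\O\cong\Sym V$ has finite length. The latter means that $V$ is an odd object of $\E.$ Then $\u$ is abelian by parity, so $V$ is primitive in $\O$ and every tensor is invariant. Also $t_{12}$ and $t_{23}$ commute, so $\Phi(t_{12},t_{23})=1.$ Now apply Theorem \ref{main} and Lemma \ref{tensor}.

As $t_{Y,X}=0$ for $Y\in\B,$ the M\"uger center of the whole category contains $\E.$ If that center is trivial, then $V=0.$
\end{proof}

For pointed $\B$ with a fiber functor, these are the metric quadruples of \cite{bn}.

\section{classification of coquasitriangular pointed hopf algebras of arbitrary dimension}

In this section $(K,\R_0)$ is a cosemisimple coquasitriangular Hopf algebra of one of two kinds. Either $K=k\Gamma$ for an abelian group $\Gamma$ and $\R_0$ is a bicharacter, or $K$ is finite-dimensional, and then it is also semisimple \cite{lr}. Let $\B$ be the category of finite-dimensional right $K$-comodules. We classify the coquasitriangular Hopf algebras with coradical $(K,\R_0).$

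\subsection{}
Fix $\u$ and let $\g=\h\ltimes\u$ be as in Section 5. Let $L=K\#\O$ be the bosonization. Its finite-dimensional comodules form $\Rep_\B(\u),$ with braiding given by the pullback of $\R_0.$ Let $\omega$ be the forgetful functor to vector spaces.

The convolution algebra $A_n=(L^{\otimes n})^*$ is the algebra of natural endomorphisms of $\omega(X_1)\otimes\cdots\otimes\omega(X_n).$ It is complete for the filtration $F^p$ dual to the coradical filtration, and $F^1$ consists of the elements vanishing on $\B.$ The $A_n$ form the Hochschild complex of $L$ with coefficients in $k.$ In the usual leg notation,
\[ dh=h^2-h^{12}+h^1\quad(h\in A_1),\qquad df=f^{2,3}-f^{12,3}+f^{1,23}-f^{1,2}\quad(f\in A_2). \]

The algebra $K$ acts on every comodule by $w\triangleleft a=w_0\R_0(w_1,a).$ For $W\in\E$ and $Y\in\B$ we have $c_{W,Y}(w\otimes y)=y_0\otimes w\triangleleft y_1$ and $c_{Y,W}=c_{W,Y}^{-1}.$ Both are natural with respect to all $K$-linear maps in $W.$ So the objects of $\Ind\E$ with the $K$-linear maps form a symmetric monoidal category $\mathcal S.$

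Write $(\g^{\otimes n})^K$ for the $K$-linear forms on $(\g^\vee)^{\otimes n}.$ They act as in Subsection 5.1 and give cocycles in $A_n.$ Any universal formula in the bracket and such tensors can be evaluated in $\mathcal S$ and then in $A_n.$ For $K=k\Gamma,$ a tensor is $K$-linear when it is supported in the degrees $\gamma$ with $\R_0(\gamma,-)=1.$

We filter $\g$ dually to the coradical filtration of $V,$ with $\h$ in degree 0. The bracket and the maps to $A_n$ respect the filtrations. The group $\exp(\u^K)$ acts on $\g$ by automorphisms in $\mathcal S.$

\begin{lemma}\label{coh}
Let $f\in F^pA_n$ and $df\in F^{p+1}.$ Then $f\equiv\lambda+dh$ modulo $F^{p+1}$ for some $\lambda\in F^p(\Lambda^n\g)^K$ and $h\in F^pA_{n-1}.$ Moreover $\lambda$ is unique modulo $F^{p+1}.$
\end{lemma}

\begin{proof}
Split the filtration of $V$ in the semisimple category $\Ind\E.$ By Subsection 2.2, this makes $L=K\#\Sym V$ a graded algebra whose grading splits the coradical filtration. The complex $A_\bullet$ is then the product of its homogeneous parts, and the map $(\Lambda^n\g)^K\to A_n$ is homogeneous. It remains to show that this map induces an isomorphism onto $H^n(L,k).$

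We use the Hochschild--Serre spectral sequence \cite{s}
\[ E_2^{ij}=H^i(K,H^j(\Sym V,k))\Longrightarrow H^{i+j}(L,k). \]
The computation of the bar homology of a symmetric algebra is universal in characteristic 0. It gives $H^j(\Sym V,k)=\Lambda^j\u,$ with exterior powers formed in $\E.$

If $K$ is semisimple, only the terms $E_2^{0j}=(\Lambda^j\u)^K$ survive. If $K=k\Gamma,$ then $\Lambda^j\u$ is a product of characters of $\Gamma.$ A nontrivial character of an abelian group has no cohomology, and $H_i(\Gamma,k)=\Lambda^i(\Gamma\otimes k).$ So in both cases $E_2^{ij}=(\Lambda^i\h\otimes\Lambda^j\u)^K.$

Each such tensor, regarded as an element of $A_{i+j},$ is a cocycle representing the corresponding class of $E_2.$ Hence the sequence degenerates. Finally, every tensor in $(\g^{\otimes n})^K$ is cohomologous to its alternation, by the identity $d(xy)=-x\otimes y-y\otimes x$ applied to adjacent legs. This gives the isomorphism.
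\end{proof}

\subsection{}
Fix a tensor $t$ as in Lemma \ref{tensor}. For $J\in1+F^1A_2$ put
\[ D(J)=\Phi(t_{12},t_{23})J^{12,3}J^{1,2}-J^{1,23}J^{2,3}. \]
We call $J$ a \emph{twist} if $D(J)=0.$ The twists are exactly the tensor structures on $\omega:\C(\B,\u,t)\to\mathrm{Vec}$ which are standard on $\B.$ Two such tensor functors are isomorphic, by an isomorphism trivial on $\B,$ exactly when the twists are related by a gauge transformation
\[ x\cdot J=x^{12}J(x^1x^2)^{-1},\qquad x\in1+F^1A_1. \]

Let $\CYB(r)=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}].$ This tensor is alternating whenever $r+r^{21}$ is invariant.

We need the following theorem of Etingof and Kazhdan; see \cite[Section 6]{ek1}, \cite[Theorem 1.2(ii) and its proof]{ek2}, and \cite{en} for another construction. There is a universal series $J(r)=1+r/2+\cdots$ in $U(\g)^{\otimes2},$ built from the bracket and $r$ and normalized with respect to the counit, for which $D(J(r))=0$ with $t=r+r^{21}.$ This identity is a formal consequence of the Lie algebra axioms, the invariance of $t,$ and the equation $\CYB(r)=0.$ That is, it holds in the PROP with these generators and relations.

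We fix normalized expressions for the homogeneous terms of the series. Then $J(r)\in1+F^1A_2$ is defined for every $r\in F^1(\g\otimes\g)^K$ with $r+r^{21}=t.$

\begin{lemma}\label{defect}
If $\CYB(r)\in F^p,$ then $D(J(r))\equiv-\frac16\CYB(r)$ modulo $F^{p+1}.$
\end{lemma}

\begin{proof}
Let $D_m$ be the part of $D(J(r))$ of degree $m$ in $r.$ We have $D_0=D_1=0.$ By the theorem just quoted, each $D_m$ is a sum of expressions containing one copy of $\CYB(r)$ and $m-2$ further copies of $r.$ So $D_m\in F^{p+1}$ for $m\ge3.$

By normalization, $D_2$ is killed by the counit in each of its three factors. The three legs of $\CYB(r)$ must therefore occupy one factor each. Thus $D_2=\kappa\CYB(r)$ for a universal constant $\kappa.$

To find $\kappa,$ take an ordinary Lie algebra and $t=0.$ Up to a coboundary, $D_2$ is $\frac14(r_{13}r_{12}+[r_{23},r_{12}]-r_{13}r_{23}).$ Alternation kills the coboundary. It sends each of the three terms of $\CYB(r)$ to $\frac13\CYB(r).$ Hence $\kappa=\frac14(-\frac12-1-\frac12)\frac13=-\frac16.$
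\end{proof}

The next proof is a successive approximation of the kind used in \cite{d2} and \cite[Section 3]{eg}.

\begin{proposition}\label{twists}
The map $r\mapsto J(r)$ induces a bijection from the $\exp(\u^K)$-orbits on
\[ \{r\in F^1(\g\otimes\g)^K \mid r+r^{21}=t,\ \CYB(r)=0\} \]
to the gauge classes of twists.
\end{proposition}

\begin{proof}
For $y\in\u^K$ we have $e^y\cdot J(r)=J(\Ad(e^y)r),$ so the map is well defined. In the $p$th step below, all congruences are modulo $F^{p+1}.$

We prove surjectivity. Let $J$ be a twist. Suppose that $r\in F^1(\g\otimes\g)^K$ satisfies
\[ r+r^{21}=t,\qquad \CYB(r)\in F^p,\qquad f:=J-J(r)\in F^p. \]
For $p=1$ we can take $r=t/2.$ By Lemma \ref{defect},
\[ 0=D(J)\equiv D(J(r))-df\equiv-\tfrac16\CYB(r)-df. \]
The uniqueness in Lemma \ref{coh} gives $\CYB(r)\in F^{p+1},$ and then $df\equiv0.$ By the same lemma, $f\equiv\rho/2+dh$ with $\rho\in F^p(\Lambda^2\g)^K$ and $h\in F^pA_1.$ Now
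\[ (1+h)\cdot J\equiv J-dh\equiv J(r+\rho),\qquad \CYB(r+\rho)\equiv\CYB(r)\equiv0. \]
So the hypothesis holds at the next step for $(1+h)\cdot J$ and $r+\rho.$ The corrections converge. Hence $J$ is gauge equivalent to $J(r)$ for an exact solution $r.$

We prove injectivity. Suppose that $J(r')=x\cdot J(r)$ with $x\in1+F^p$ and $r'-r\in F^p,$ as is automatic for $p=1.$ Then $(r'-r)/2\equiv-d(x-1),$ and $r'-r$ is alternating. Lemma \ref{coh} gives first $r'\equiv r,$ and then $x\equiv e^y$ for some $y\in F^p\u^K.$ Replace $r$ by $\Ad(e^y)r$ and $x$ by $xe^{-y}.$ The hypothesis now holds at the next step. The product of the elements $e^y$ converges in $\exp(\u^K)$ and carries the original $r$ to $r'.$
\end{proof}

\subsection{}
By a \emph{classical datum} we mean a quadruple $(K,\R_0,\u,r).$ Here $(K,\R_0)$ is as above, $\u$ is a pronilpotent Lie algebra in the M\"uger center of $\B,$ and $r\in(\g\otimes\g)^K$ satisfies the following conditions:
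\begin{enumerate}
\item the component of $r$ in $\h\otimes\h$ is zero;
\item the tensor $t=r+r^{21}$ is $K$-colinear and $\u$-invariant;
\item $\CYB(r)=0.$
\end{enumerate}
Put $J=J(r)$ and $J_{21}(a,b)=J(b,a).$ Let $H(K,\R_0,\u,r)$ be the coalgebra $L=K\#\O$ with the product and the form
\[ a\cdot b=J^{-1}(a_1,b_1)\,a_2b_2\,J(a_3,b_3),\qquad \R=J_{21}^{-1}*\R_0*e^{t/2}*J. \]
We can now state the second main result.

\begin{theorem}\label{hopf}
Each $H(K,\R_0,\u,r)$ is a coquasitriangular Hopf algebra with coradical $(K,\R_0).$ Every coquasitriangular Hopf algebra which is pointed, or whose coradical is a finite-dimensional Hopf subalgebra, is isomorphic to one of them.

Two classical data give isomorphic coquasitriangular Hopf algebras if and only if there are an isomorphism $(K,\R_0)\to(K',\R_0')$ and a compatible isomorphism $\u\to\u'$ carrying $r$ into the $\exp(\u'^{K'})$-orbit of $r'.$
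\end{theorem}

\begin{proof}
The given formulas define the coquasitriangular bialgebra reconstructed from the tensor functor $(\omega,J)$ on $\C(\B,\u,t).$ This category is rigid, so there is an antipode. The coradical is unchanged, with its product and its form, since $J$ and $e^{t/2}$ lie in $1+F^1.$

Let $(H,\R)$ be as in the statement, with coradical $(K,\R_0).$ If $H$ is pointed, then the existence of $\R_0$ forces its group of group-likes to be abelian. By Propositions \ref{deq} and \ref{classical} and Lemma \ref{tensor}, the comodule category of $H$ is identified with some $\C(\B,\u,t),$ compatibly with $\B.$ The forgetful functor of $H$ becomes an exact tensor functor $\omega'$ which agrees with $\omega$ on $\B.$

An exact functor to vector spaces has the form $\Hom(-,N)^*$ for an injective ind-object $N,$ and its restriction to $\B$ determines $\soc N.$ An isomorphism between the socles of two injective objects extends to the objects. Hence $\omega'\cong\omega$ as functors, by an isomorphism trivial on $\B.$ The tensor structure of $\omega'$ thus becomes a twist. By Proposition \ref{twists} we may assume that it is $J(r).$ Reconstruction gives $(H,\R)\cong H(K,\R_0,\u,r).$

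An isomorphism between two of these Hopf algebras identifies the coradicals. It then amounts to a braided tensor equivalence which is the identity on $\B$ and is compatible with the fiber functors. By Propositions \ref{deq} and \ref{classical}, we may assume that this equivalence is induced by an isomorphism $(\u,t)\cong(\u',t').$ Compatibility with the fiber functors then says that $J(r)$ and $J(r')$ are gauge equivalent, and Proposition \ref{twists} applies. The converse follows from the same proposition.
\end{proof}

Since path coalgebras are pointed, the theorem covers all coquasitriangular Hopf structures on them, up to isomorphism. This includes those whose form is not concentrated in degree 0, which were left open in \cite[Subsection 3.5]{hl}.

\subsection{}
In finite dimension the result takes an elementary form.

\begin{corollary}\label{fd}
Finite-dimensional coquasitriangular Hopf algebras with the dual Chevalley property are classified up to isomorphism by quadruples $(K,\R_0,V,r).$ Here $(K,\R_0)$ is a semisimple coquasitriangular Hopf algebra, $V$ is an odd object of $\E,$ and $r:V\otimes V\to k$ is a $K$-linear form such that $r+r\circ c_{V,V}$ is $K$-colinear.

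The corresponding Hopf algebra $H$ is generated by $K$ and $V,$ with $\Delta(v)=v_0\otimes v_1+1\otimes v$ and the defining relations
\begin{gather}
va=a_1(v\triangleleft a_2),\label{r1}\\
vw-w_0(v\triangleleft w_1)=r(v,w)1-r(v_0,w_0)v_1w_1\label{r2}
\end{gather}
for $a\in K$ and $v,w\in V.$ Its form $\R$ restricts to $\R_0$ on $K\otimes K,$ to $r$ on $V\otimes V,$ and to zero on $K\otimes V$ and $V\otimes K.$ Moreover $H$ has dimension $2^{\dim V}\dim K$ and is a cocycle deformation of $K\#\Sym V.$
\end{corollary}

\begin{proof}
As in Corollary \ref{finite}, $V$ is odd and $\g=\u$ is abelian. So invariance and the Yang--Baxter equation are automatic, and $\exp(\u^K)$ acts trivially. Also $\Phi(t_{12},t_{23})=1,$ so $J(r)$ is a Hopf 2-cocycle. Theorem \ref{hopf} now gives the classification, the dimension and the last assertion.

We have $r\in F^2$ and $\R\equiv\R_0*(1+r)$ modulo $F^4.$ This gives the stated values of $\R.$ Substitute the pairs $(v,a)$ and $(v,w)$ for $(x,y)$ in the axiom $y_1x_1\R(x_2,y_2)=\R(x_1,y_1)x_2y_2.$ The results are \eqref{r1} and \eqref{r2}.

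Since $\gr H=K\#\Sym V,$ the algebra $H$ is generated by $K$ and $V.$ Filter the algebra defined by \eqref{r1} and \eqref{r2} by degree in $V.$ Its associated graded algebra is a quotient of $K\#\Sym V,$ so its dimension is at most $\dim H.$ Hence these relations suffice.
\end{proof}

For $K=k\Gamma,$ relations \eqref{r1} and \eqref{r2} are those of \cite[Theorem 6.4]{hl}, up to conventions, with the constants there expressed through $r.$ By duality, the corollary classifies the finite-dimensional quasitriangular Hopf algebras with the Chevalley property.

\subsection{}
We close with the application to algebraic groups. Let $G$ be a connected solvable affine algebraic group with maximal torus $T,$ Lie algebra $\g,$ and unipotent radical $\exp\u.$ Let $\Gamma$ be the character group of $T.$ For an alternating bicharacter $\beta$ of $\Gamma,$ let $S_\beta\subset T$ be the subgroup with character group $\Gamma/\operatorname{rad}\beta.$

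\begin{corollary}
The gauge classes of Hopf 2-cocycles on $\O(G)$ are in bijection with the pairs $(\beta,[r]).$ Here $\beta$ is an alternating bicharacter of $\Gamma,$ and $[r]$ is an orbit of the centralizer of $S_\beta$ in $G$ on the $S_\beta$-invariant solutions $r\in\g\wedge\u$ of $\CYB(r)=0.$
\end{corollary}

\begin{proof}
A Hopf 2-cocycle is a tensor structure on the forgetful functor of $\Rep G.$ Its restriction to $\B=\Rep T$ has a class in $H^2(\Gamma,k^\times),$ that is, an alternating bicharacter $\beta.$ After a gauge transformation, the restriction is a fixed cocycle $\eta$ of class $\beta$ inflated from $\Gamma/\operatorname{rad}\beta.$

Use $\eta$ to identify $\B$ with the comodules over $(K,\R_0)=(k\Gamma,\beta).$ Then $\Rep G=\C(\B,\u,0).$ Since $\eta$ is inflated, $\mathcal S$ is identified with the category of $T$-modules and $S_\beta$-linear maps, with its usual symmetry. By Proposition \ref{twists}, the tensor structures extending $\eta,$ modulo gauge transformations trivial on $\B,$ correspond to the stated solutions $r$ modulo $\exp(\u^{S_\beta}).$

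A gauge transformation preserving $\eta$ is the product of one that is trivial on $\B$ and an element $s\in T.$ The latter sends $J(r)$ to $J(\Ad(s)r).$ Finally, $T\ltimes\exp(\u^{S_\beta})$ is the centralizer of $S_\beta$ in $G.$
\end{proof}

The case $\beta=1$ follows from \cite[Theorem 3.2]{eg}, and the case of central $S_\beta$ is treated in \cite{g}.

\end{document}
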